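\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator*{\osc}{osc}

\title[2D Gaussian directed polymer in the supercritical regime]{The maximum of the two dimensional Gaussian directed polymer in the supercritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two dimensional Gaussian directed polymer at small inverse temperature $\beta$, with no upper bound on its length. This covers the supercritical regime, and also the case where the length is sent to infinity first. Let $\xi=e^{\pi/(2\beta^2)}$. We find the leading order of the maximum of the recentered log-partition function on boxes of radius $\xi^a$, $0<a\le1$. For $a<1$ we show that the field at scale $r=\xi^a$ is asymptotically a Gaussian free field with variance $1/\log(\xi/r)$. We also prove that at most times the favorite endpoint of the polymer has probability $\exp(-\pi/\beta^2+(2\sqrt{2\pi}+o(1))/\beta)$. The main tool is a Harnack inequality that holds uniformly in time.
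\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the two dimensional Gaussian directed polymer at times beyond the critical one, and in particular its largest values. The model is as follows.

\subsection{Model and background}
Let $(\omega(i,x))_{i\ge1,x\in\Z^2}$ be independent standard Gaussian variables under $\P$. Let $S$ be a simple random walk on $\Z^2$ with transition matrix $P$, and write $p_t(x)=P^t(0,x)$. For $\beta>0$ and integers $s\le t$, put
\[
Z_{s,t}(x,z):={\rm E}\Big[e^{\sum_{i=s+1}^t(\beta\omega(i,S_i)-\beta^2/2)}\one_{\{S_t=z\}}\,\Big|\,S_s=x\Big].
\]
The partition function and the endpoint distribution are
\[
Z_N(x):=\sum_zZ_{0,N}(x,z),\qquad \mu_N(x,z):=Z_{0,N}(x,z)/Z_N(x).
\]
The expected number of collisions of two walks is $R_n:=\sum_{i=1}^np_{2i}(0)=\pi^{-1}(\log n+c_0)+O(1/n)$. It determines a length and a time,
\[
\xi:=e^{\pi/(2\beta^2)},\qquad T:=\max\{n:\beta^2R_n\le1\}\asymp\xi^2 .
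\]
In the customary scaling $\beta=\hat\beta/\sqrt{R_N}$ one has $T\asymp N^{1/\hat\beta^2}$. The subcritical, critical and supercritical regimes $\hat\beta<1$, $\hat\beta=1$, $\hat\beta>1$ thus correspond to $N\ll T$, $N\asymp T$ and $N\gg T$.

Much is known for $N\lesssim T$. Caravenna, Sun and Zygouras proved that for $\hat\beta<1$ the field $\log Z_N$ has Gaussian, logarithmically correlated fluctuations \cite{CSZ17,CSZ20}, and they constructed the scaling limit of $Z_N$ at criticality \cite{CSZ23}. Cosco, Nakajima and Zeitouni showed that
\begin{equation}\label{e:CNZ}
\frac{\max_{|x|\le\sqrt N}\log Z_N(x)}{\sqrt{\log N}}\to\sqrt2\int_0^1\sigma(u)\,du,\qquad \sigma(u):=\sqrt{\frac{\hat\beta^2}{1-\hat\beta^2u}},
\end{equation}
first for $\hat\beta<1$ \cite{CNZ1} and then for $\hat\beta=1$ \cite{CNZ2}.

For $N\gg T$ the model is expected to belong to the $2+1$ dimensional KPZ class. Its moments are then exponentially large in $N/T$, and the methods just mentioned do not apply. The free energy ${\rm F}(\beta):=\lim_N N^{-1}\E\log Z_N(0)$ is known to be of order $-1/T$ \cite{Lac,BL,BCT,BN}. Its negativity implies that the endpoint localizes \cite{CH,CSY,Var,BC}. Steady states of the related Burgers equation have been obtained by compactness \cite{Dun}. The physics literature predicts much more \cite{KPZ,NT}: at all late times, the surface $\log Z_N$ should be Gaussian at lengths $r\ll\xi$, with an effective noise variance proportional to $1/\log(\xi/r)$. We are not aware of an earlier proof of this, nor of results on the extremes in this regime.

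\subsection{Main results}
The restrictions of $Z_N$ to even and to odd sites are independent. We therefore work on $\LL:=\{x\in\Z^2:x_1+x_2\text{ even}\}$, and set $\Lambda_r:=\{x\in\LL:|x|\le r\}$, where $|\cdot|$ is the sup norm. Since $\log Z_N(0)$ is of order $-N/T$ at large times, the field has to be recentered.

\begin{thm}\label{t:max}
Fix $a\in(0,1]$. Let $L=L(\beta)\asymp\xi^a$, and let $N=N(\beta)\ge L^2$ be arbitrary. Then, in probability,
\[
\lim_{\beta\to0}\ \beta\max_{x\in\Lambda_L}\log\frac{Z_N(x)}{Z_N(0)}=2\sqrt{2\pi}\,\big(1-\sqrt{1-a}\big)=:\mm(a).
\]
\end{thm}

In the customary scaling this says that for \emph{every} $\hat\beta>0$ and $0<b\le\min(1,\hat\beta^{-2})$,
\[
\frac1{\sqrt{\log N}}\max_{x\in\Lambda_{N^{b/2}}}\log\frac{Z_N(x)}{Z_N(0)}\to\sqrt2\int_0^b\sigma(u)\,du .
\]
So \eqref{e:CNZ} persists in the supercritical regime, all the way to the pole of $\sigma$.

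The next result concerns the localized polymer, with $N\to\infty$ taken first. Let $J_n:=\max_z\mu_n(0,z)$ be the probability of the favorite site. Let $V_n$ be the least cardinality of a set that carries half of $\mu_n(0,\cdot)$.

\begin{thm}\label{t:fav}
For $\varepsilon>0$, let $\mathcal G_n$ be the event that
\[
\Big|\log J_n+\frac{\pi}{\beta^2}-\frac{2\sqrt{2\pi}}{\beta}\Big|\le\frac\varepsilon\beta\qquad\text{and}\qquad\Big|\log V_n-\frac\pi{\beta^2}\Big|\le\Big(\log\frac1\beta\Big)^9 .
\]
Then $\lim_{\beta\to0}\limsup_{N\to\infty}N^{-1}\sum_{n=1}^N\P(\mathcal G_n^c)=0$.
\end{thm}

Thus the polymer occupies about $\xi^2$ sites, and its favorite site outweighs a typical one by a factor $e^{(2\sqrt{2\pi}+o(1))/\beta}$. The classical approach \cite{CH,CSY} goes through the replica overlap, which lies between $J_n^2$ and $J_n$. It leaves even the leading order of $\log J_n$ open by a factor of two.

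The third result confirms the prediction described above.

\begin{thm}\label{t:gff}
Fix $a\in(0,1)$ and $\phi\in C_c^\infty(\mathbb R^2)$ with $\int\phi=0$. Let $r=\xi^a$, and let $N=N(\beta)$ be arbitrary subject to $N/r^2\to\infty$. As $\beta\to0$,
\[
\sqrt{\log(\xi/r)}\ \frac2{r^2}\sum_{x\in\LL}\phi(x/r)\log\frac{Z_N(x)}{Z_N(0)}
\]
converges in law to a centered Gaussian variable of variance $\iint\phi(x)\phi(y)\log\frac1{\|x-y\|_2}\,dx\,dy$.
\end{thm}

Theorems \ref{t:max} and \ref{t:gff} are uniform in $N$. They therefore also describe every limit point, as $N\to\infty$ at fixed small $\beta$, of the law of the increments of $\log Z_N$. Both rest on the following locality principle. Put
\[
H_m:=\frac{2\log(eT)}{\log(eT/m)},\qquad 1\le m\le T .
\]
We have $2\le H_m\le2\log(eT)$, and $H_m\le2/\varepsilon$ if $m\le T^{1-\varepsilon}$. Call $m$ \emph{admissible} if it is even and $16\le m\le T$.

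\begin{thm}\label{t:loc}
There are $C,\beta_0>0$ such that for $\beta\le\beta_0$, admissible $m$, all $N\ge m$, $1\le r\le\sqrt m$ and $\lambda\ge1$,
\[
\P\Big(\osc_{\Lambda_r}\log\frac{Z_N}{Z_m}>\log\Big(1+e^{(\lambda\log H_m)^2}\Big(\frac r{\sqrt m}\Big)^{1/2}\Big)\Big)\le\frac C\lambda .
\]
\end{thm}

Here $\osc$ stands for maximum minus minimum. In particular, the environment after time $T$ changes the increments of $\log Z_N$ on $\Lambda_{\sqrt T}$ by $O((\log\log T)^2)$ in probability, however large $N$ is.

We do not treat boxes much larger than $\xi$, where the unknown KPZ exponents should take over. Nor do we prove that the steady state is unique. The constants in Theorems \ref{t:max}--\ref{t:gff} come from results for $N\lesssim T$. These and our other external inputs are stated in Appendix \ref{a:quoted}.

\subsection{Notation}
We regard $Z_{s,t}$ as a matrix, so that $Z_{s,t}Z_{t,u}=Z_{s,u}$ and $Z_N=Z_{0,N}\one$. Measures act on the left and functions on the right. We write $\mathcal F_n$ for the $\sigma$-field of the environment up to time $n$, $\|\cdot\|_p$ for the norm of $L^p(\P)$, and
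\[
F_n:=\E\log Z_n(0).
\]
The constants $C,c>0$ may change from line to line. They may depend on the moment exponents in use, but not on $\beta$ or on any time or position. We always assume $\beta$ small in terms of these exponents. Since $H_m\ge2$, multiplicative constants are absorbed in $H_m^C$.

\subsection{Outline of the proof}
We have $Z_N(x)/Z_m(x)=\sum_z\mu_m(x,z)f(z)$, where $f=Z_{m,N}\one$ is independent of $\mathcal F_m$. Two facts are needed.

The first is that $\mu_m(x,z)$ is regular in $x$ on the scale $\sqrt m$. This gives a Harnack inequality for arbitrary $f$ (Proposition \ref{p:harnack}). As in \cite{CNZ2}, where the terminal condition is flat, the regularity is read off from a $2\times2$ determinant of partition functions. We need a point-to-point version and prove it differently, by using that the determinant lies in an antisymmetric sector of the replica semigroup (Appendix \ref{a:mom}).

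The second fact is that $f$ is not too rough on the scale $\sqrt m$. Moments of $f$ are of no use here. We argue instead that a polymer could exploit a rough terminal condition to gain free energy, whereas $F_n$ is non-increasing in $n$ (Lemma \ref{l:apriori}). This is a coarse-grained counterpart of the bound on the gradient by the growth rate that is used for the Burgers equation in \cite{DGR,Dun}.

Section \ref{s:maxgff} deduces Theorems \ref{t:max} and \ref{t:gff}. In Section \ref{s:fav} we reverse time and apply the Harnack inequality to the endpoint distribution. For the lower bound on $J_n$ we must show that this distribution is rarely spread over many boxes of size $\xi$. We do so by making an argument of \cite{Var,BC} quantitative, with the help of fractional moments as in \cite{CV,Lac}.

\section{Preliminaries}
\subsection{Convexity}
For a probability measure $\rho$ and a convex function $\varphi$, Jensen's inequality and translation invariance give
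\begin{equation}\label{e:jensen}
\E\varphi(\rho Z_{0,t}\one)\le\E\varphi(Z_t(0)).
\end{equation}
Hence $F_{n+t}\ge F_n+F_t$ and $\E Z_{n+t}(0)^2\le\E Z_n(0)^2\,\E Z_t(0)^2$. In particular $F_t\le t\,{\rm F}(\beta)$. Since $Z_n(0)$ is a martingale, $F_n$ is non-increasing, and $\E Z_n(0)^{\pm p}$ is non-decreasing for $p\ge1$. Decomposing on a collision time of two walks gives
\begin{equation}\label{e:cov}
0\le{\rm Cov}(Z_t(z),Z_t(z'))\le(e^{\beta^2}-1)\,\E Z_t(0)^2\sum_{i=1}^tp_{2i}(z-z').
\end{equation}
The first inequality of the next lemma appears in \cite{LX,CNZ2}.

\begin{lem}\label{l:chen}
Let $X\not\equiv0$ be a finite combination of the $Z_{s,t}(x,z)$ with non-negative coefficients. If $\E X=1$ and $p>0$, then $\E X^{-p}\le(\E X^2)^{p(p+1)/2}$. In general, for $0<\theta<1$,
\[
\log\E X^\theta\le\theta(1-\theta)\,\E\log X+\theta^2\log\E X .
\]
\end{lem}
\begin{proof}
The function $\log X$ is convex and Lipschitz in $\omega$. By Theorem \ref{q:chen}, $\Psi(q)=q^{-1}\log\E X^q$ is convex. Compare its values at $-p,1,2$, and then at $0,\theta,1$.
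\end{proof}

\subsection{Moment estimates}
Define
\[
\Delta_t(x,y;z,z'):=Z_{0,t}(x,z)Z_{0,t}(y,z')-Z_{0,t}(y,z)Z_{0,t}(x,z').
\]
The following is proved in Appendix \ref{a:mom}.

\begin{prop}\label{p:mom}
Let $p\ge2$, $2\le t\le T$ and $z,z'\in\Z^2$. Then
\begin{equation}\label{e:p2p}
\|Z_{0,t}(0,z)\|_p\le H_t^C\,t^{-1}e^{-c|z|^2/t},
\end{equation}
and for $x,y\in\Lambda_{\sqrt t}$,
\begin{equation}\label{e:det}
\|\Delta_t(x,y;z,z')\|_p\le H_t^C\Big(\frac{|x-y|}{\sqrt t}\Big)^{1/2}t^{-2}e^{-c(|z|^2+|z'|^2)/t}.
\end{equation}
\end{prop}

\begin{cor}\label{c:mom}
Let $p\ge2$ and $2\le t\le T$. Then
\begin{equation}\label{e:pm}
\|Z_t(0)^{\pm1}\|_p\le H_t^C,\qquad\E|\log Z_t(0)|\le C\log H_t ,
\end{equation}
and for $x,y\in\Lambda_{\sqrt t}$,
\begin{equation}\label{e:mu}
\|\mu_t(x,z)-\mu_t(y,z)\|_p\le H_t^C\Big(\frac{|x-y|}{\sqrt t}\Big)^{1/2}t^{-1}e^{-c|z|^2/t}.
\end{equation}
If $m$ is admissible and $x,z\in\LL$ satisfy $|x-z|\le2\sqrt m$, then
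\begin{equation}\label{e:neg}
\|Z_{0,m}(x,z)^{-1}\|_p\le H_m^C\,m .
\end{equation}
\end{cor}
\begin{proof}
Sum \eqref{e:p2p} over $z$ and use Lemma \ref{l:chen} to get the first bound in \eqref{e:pm}. The second follows since $|\log u|\le\log(u+u^{-1})$. For \eqref{e:mu}, apply H\"older's inequality to
\[
\mu_t(x,z)-\mu_t(y,z)=\frac{\sum_{z'}\Delta_t(x,y;z,z')}{Z_t(x)Z_t(y)} .
\]
In the setting of \eqref{e:neg}, the local limit theorem gives $p_m(z-x)\ge c/m$. Apply Lemma \ref{l:chen} and \eqref{e:p2p} to $Z_{0,m}(x,z)/p_m(z-x)$.
\end{proof}

\section{Locality}
Throughout this section $m$ is admissible and $H=H_m$. For $f:\LL\to[0,\infty)$, $k\ge1$ and $c>0$, set
\[
\bar f_k:=\frac1m\sum_{z\in\Lambda_{k\sqrt m}}f(z),\qquad\langle f\rangle_c:=\frac1m\sum_{z\in\LL}e^{-c|z|^2/m}f(z).
\]

\subsection{A Harnack inequality}
\begin{prop}\label{p:harnack}
Let $p\ge8$, let $f\ge0$ be deterministic, and let $w(x):=\sum_z\mu_m(x,z)f(z)$. For $1\le r\le\sqrt m$,
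\begin{gather}
\Big\|\osc_{\Lambda_r}w\Big\|_p\le H^C\Big(\frac r{\sqrt m}\Big)^{1/2}\langle f\rangle_c,\qquad\Big\|\max_{\Lambda_{\sqrt m}}w\Big\|_p\le H^C\langle f\rangle_c,\label{e:hup}\\
\Big\|\max_{\Lambda_{\sqrt m}}w^{-1}\Big\|_p\le H^C/\bar f_1 .\label{e:hlow}
\end{gather}
\end{prop}
\begin{proof}
We use Kolmogorov's chaining in the following form. If $\|X(x)-X(y)\|_p\le D|x-y|^{1/2}$ on $\Lambda_r$, then $\|\osc_{\Lambda_r}X\|_p\le CDr^{1/2}$. Indeed, the $O(r^24^{-j})$ links of length $O(2^j)$ contribute at most $CD(r2^{-j})^{2/p}2^{j/2}$, and $2/p<1/2$.

By \eqref{e:mu}, $\|w(x)-w(y)\|_p\le H^C(|x-y|/\sqrt m)^{1/2}\langle f\rangle_c$ on $\Lambda_{\sqrt m}$. By \eqref{e:p2p} and \eqref{e:pm}, $\|w(0)\|_p\le H^C\langle f\rangle_c$. This gives \eqref{e:hup}.

For \eqref{e:hlow} we may set $f=0$ outside $\Lambda_{\sqrt m}$, since this decreases $w$. Then $\langle f\rangle_c\le\bar f_1$. By convexity of $u\mapsto1/u$,
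\[
\frac1{w(x)}\le\frac{Z_m(x)}{(m\bar f_1)^2}\sum_z\frac{f(z)}{Z_{0,m}(x,z)} .
\]
So \eqref{e:pm} and \eqref{e:neg} give $\|w(x)^{-1}\|_{3p}\le H^C/\bar f_1$ on $\Lambda_{\sqrt m}$. H\"older's inequality now yields $\|w(x)^{-1}-w(y)^{-1}\|_p\le H^C(|x-y|/\sqrt m)^{1/2}/\bar f_1$, and chaining completes the proof.
\end{proof}

\subsection{A bound that is uniform in time}
\begin{lem}\label{l:apriori}
Let $n\ge0$ and let $f$ have the law of the field $Z_n$. For every integer $k\ge1$,
\begin{equation}\label{e:apriori}
\E\log\bar f_k\le F_{n+km}+Ck\log H,\qquad\E\log(\bar f_k/\bar f_1)\le Ck\log H .
\end{equation}
\end{lem}
\begin{proof}
Let $B(x,z):=m^{-1}\one_{\{|x-z|\le2\sqrt m\}}$ on $\LL\times\LL$. By \eqref{e:neg}, $\E\log(mZ_{0,m}(x,z))\ge-C\log H$ whenever $B(x,z)>0$. Let $\rho$ be a finitely supported measure and $g$ a positive function on $\LL$. Concavity of the logarithm, with weights proportional to $\rho(x)B(x,z)g(z)$, gives
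\begin{equation}\label{e:replace}
\E\log(\rho Z_{0,m}g)\ge\log(\rho Bg)-C\log H .
\end{equation}
Realize $f$ as $Z_{km,km+n}\one$, so that
\[
Z_{n+km}(0)=\delta_0Z_{0,m}Z_{m,2m}\cdots Z_{(k-1)m,km}f .
\]
The factors are independent. Apply \eqref{e:replace} to each of the $k$ matrices in turn, conditionally on all other factors. This gives
\[
F_{n+km}\ge\E\log(B^kf)(0)-Ck\log H .
\]
For $z\in\Lambda_{k\sqrt m}$, consider the chains from $0$ to $z$ whose $i$-th point is within $\sqrt m/2$ of $iz/k$. They show that $B^k(0,z)\ge c^k/m$. Thus $(B^kf)(0)\ge c^k\bar f_k$, which proves the first claim.

Since $f$ is stationary, Jensen's inequality gives $\E\log\bar f_1\ge F_n-C$. The second claim follows because $F_{n+km}\le F_n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:loc}}
Let $f=Z_{m,N}\one$ and $w=Z_N/Z_m$. Apply Proposition \ref{p:harnack} with $p=8$, conditionally on $f$, and let $c\le1$ be the constant there. By the Cauchy--Schwarz and Markov inequalities, with probability at least $1-1/\lambda$,
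\begin{equation}\label{e:ratio}
\frac{\max_{\Lambda_r}w}{\min_{\Lambda_r}w}\le1+\osc_{\Lambda_r}w\cdot\max_{\Lambda_{\sqrt m}}w^{-1}\le1+\lambda H^C\Big(\frac r{\sqrt m}\Big)^{1/2}\frac{\langle f\rangle_c}{\bar f_1}.
\end{equation}
Let $K=\lceil\lambda\log H\rceil$. Since $\bar f_k\ge\bar f_1$, Lemma \ref{l:apriori} and Markov's inequality give
\[
\P(\bar f_k>e^{ck^2/8}\bar f_1)\le C(\log H)/k .
\]
The sum of these bounds over $k=K,2K,4K,\dots$ is at most $C/\lambda$. Outside these events,
\[
\langle f\rangle_c\le\bar f_K+\sum_{k=2K,4K,\dots}e^{-ck^2/4}\bar f_k\le Ce^{K^2}\bar f_1 .
\]
Insert this in \eqref{e:ratio}. We obtain the theorem with $(C\lambda\log H)^2$ in the exponent, and it remains to rescale $\lambda$. \qed

\section{The maximum and the fluctuations}\label{s:maxgff}
\subsection{Matching the parameters}
Given $a\in(0,1]$, let $n$ be the largest integer with $\beta^2R_n\le a$, and let $\beta':=\sqrt{a/R_n}$. Then
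\[
n\le T,\qquad n=e^{-c_0}\xi^{2a}+O(1),\qquad0\le\beta'-\beta\le C\beta/(n\log n).
\]
Fix an integer $\tau$. Bound the environment seen by a path at each time by its maximum over the accessible sites. This gives
\[
\E\max_{|x|\le n}\big|\log Z^{\beta'}_{\tau n}(x)-\log Z^{\beta}_{\tau n}(x)\big|\le C_\tau(\beta'-\beta)\,n\sqrt{\log n}=o(\beta).
\]
Consequently Theorems \ref{q:max} and \ref{q:ew}, with $\hat\beta^2=a$, hold with $\beta$ in place of $\beta'$.

\subsection{Proof of Theorem \ref{t:max}}
Let $D=\{x\in\Z^2:|x|\le\sqrt n\}$. Since $\beta^2\log n\to\pi a$, Theorem \ref{q:max} gives $\beta\max_D\log Z_n\to\mm(a)$. Each of $D$ and $\Lambda_L$ is covered by a bounded number $k$ of $\Z^2$-translates of the other. A union bound and the Harris inequality give
\begin{align*}
\P(\max\nolimits_{\Lambda_L}Z_n>u)&\le k\,\P(\max\nolimits_DZ_n>u),\\
\P(\max\nolimits_{\Lambda_L}Z_n\le u)^k&\le\P(\max\nolimits_DZ_n\le u).
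\end{align*}
Hence $\beta\max_{\Lambda_L}\log Z_n\to\mm(a)$. Also $\beta\log Z_n(0)\to0$ by \eqref{e:pm}.

Let $m$ be the largest even integer not exceeding $\min(n,L^2)$. Cover $\Lambda_L$ by a bounded number of overlapping $\LL$-translates of $\Lambda_{\sqrt m}$. On each of them apply Theorem \ref{t:loc}, with $\lambda=\log\log T$, to $Z_N/Z_m$ and to $Z_n/Z_m$. With probability tending to one,
\[
\osc_{\Lambda_L}\log(Z_N/Z_n)\le C(\log\log T)^4=o(1/\beta). \qed
\]

\subsection{Proof of Theorem \ref{t:gff}}
Here constants may depend on $a$ and $\phi$. Let $m_*$ be the largest even integer not exceeding $T^{(1+a)/2}$, so that $H_t\le C$ for $t\le m_*$. Write
\[
X_t:=\frac2{\beta r^2}\sum_{x\in\LL}\phi(x/r)\log\frac{Z_t(x)}{Z_t(0)} .
\]
Since $\log(\xi/r)=\pi(1-a)/(2\beta^2)$, we must show that $X_N$ converges to a centered Gaussian variable of variance
\[
v:=\frac2{\pi(1-a)}\iint\phi(x)\phi(y)\log\frac1{\|x-y\|_2}\,dx\,dy .
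\]

\emph{Step 1: times of order $r^2$.} Fix a large integer $\tau$. By \eqref{e:pm}, errors of size $O(1/r)$ in the test function are negligible. This allows us to replace $r$ by $e^{c_0/2}\sqrt n$. It also allows us to replace $\log Z_{\tau n}(0)$ by $F_{\tau n}$, because $r^{-2}\sum_{\LL}\phi(x/r)=O(1/r)$.

The sum in Theorem \ref{q:ew} splits into independent even and odd parts, which have the same law up to such an error. Taking square roots of characteristic functions shows that each part is asymptotically Gaussian with half the variance. Hence $X_{\tau n}$ converges to a centered Gaussian variable of variance
\[
v_\tau=\frac2{1-a}\iint\phi(x)\phi(y)\int_0^{\tau e^{-c_0}}\frac{e^{-\|x-y\|_2^2/(2s)}}{2\pi s}\,ds\,dx\,dy .
\]
Since $\int\phi=0$, we have $v_\tau\to v$ as $\tau\to\infty$.

\emph{Step 2: times up to $m_*$.} Let $\tau n\le s<s'\le\min(2s,m_*)$ and $x\in\Lambda_{\sqrt s}$. Put $W=Z_{s'}/Z_s$ and $d(z)=\mu_s(x,z)-\mu_s(0,z)$. Since $\sum_zd(z)=0$,
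\[
W(x)-W(0)=\sum_zd(z)\big((Z_{s,s'}\one)(z)-1\big).
\]
By independence, \eqref{e:cov} and \eqref{e:mu},
\[
\|W(x)-W(0)\|_2^2\le C\beta^2s\,\max_z\|d(z)\|_2\sum_z\|d(z)\|_2\le C\beta^2|x|/\sqrt s .
\]
Moreover $\|W(x)^{-1}\|_2\le C$ by \eqref{e:jensen} and \eqref{e:pm}. Therefore
\[
\E|\log W(x)-\log W(0)|\le C\beta(|x|/\sqrt s)^{1/2}.
\]
Summing over dyadic times gives $\E|X_{N\wedge m_*}-X_{\tau n}|\le C\tau^{-1/4}$.

\emph{Step 3: later times.} If $N>m_*$, apply Theorem \ref{t:loc} with $m=m_*$, $\lambda=\log\log T$ and radius $Cr$. Since $r/\sqrt{m_*}\le T^{-c}$, we get $X_N-X_{m_*}\to0$ in probability. The theorem follows by letting $\beta\to0$ and then $\tau\to\infty$. \qed

\section{The favorite site}\label{s:fav}
In this section $m$ is the largest admissible integer and $A:=\log\log T$. Thus
\[
\log m=\pi/\beta^2+O(1),\qquad A=2\log(1/\beta)+O(1),\qquad H_m\le e^{CA}.
\]
We write ``w.h.p.'' for ``with probability tending to one as $\beta\to0$, uniformly in $n$''. Let $M:=\max_{\Lambda_{\sqrt m}}Z_m$. By Theorem \ref{t:max} and \eqref{e:pm},
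\begin{equation}\label{e:M}
\beta\log M\to\mm(1)=2\sqrt{2\pi}\quad\text{in probability.}
\end{equation}
Fix an even integer $\ell\in[\sqrt m/2,\sqrt m]$ and partition $\LL$ into the \emph{cells} $\mathcal C_j=\LL\cap(\ell j+[0,\ell)^2)$, $j\in\Z^2$. Note that $\mathcal C_0\subset\Lambda_{\sqrt m}$.

\subsection{Time reversal}
Let $\rho_n:=\mu_n(0,\cdot)$ and $\nu_n:=\rho_nP$. Each of these lives on one parity class, which we identify with $\LL$ by a shift. We have
\[
\rho_n(z)\le4\nu_n(z+(1,0)),\qquad\max\nu_n\le J_n\le4\max\nu_n .
\]
Let $\widetilde Z$ denote partition functions in the environment $\widetilde\omega(i,\cdot)=\omega(n+m+1-i,\cdot)$, $1\le i\le m$, which is independent of $\mathcal F_n$. Reading paths backwards gives
\begin{equation}\label{e:rev}
\nu_{n+m}=\Xi^{-1}\,\widetilde Z_{0,m}\nu_n,\qquad\Xi:=Z_{n+m}(0)/Z_n(0),
\end{equation}
where on the right $\nu_n$ is regarded as a function. By \eqref{e:jensen} and \eqref{e:pm}, $\E(\Xi+\Xi^{-1})\le e^{CA}$. So $|\log\Xi|\le A^2$ w.h.p.

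\subsection{Upper bound}
We first upgrade \eqref{e:M} to a moment bound.

\begin{lem}\label{l:M}
$\limsup_{\beta\to0}\beta\log\|M\|_2\le\mm(1)$.
\end{lem}
\begin{proof}
Fix $K\ge3$. Let $m'$ be the largest even integer not exceeding $me^{-K/\beta}$. Put $M':=\max_{\Lambda_{\sqrt m}}Z_{m'}$ and $w:=Z_m/Z_{m'}$.

Cover $\Lambda_{\sqrt m}$ by $Cm/m'$ translates of $\Lambda_{\sqrt{m'}}$. On each of them use \eqref{e:hup} at time $m'$, with $p=K^2$ and conditionally on $f=Z_{m',m}\one$, and then use \eqref{e:pm}. This gives
\[
\Big\|\max_{\Lambda_{\sqrt m}}w\Big\|_{K^2}\le e^{1/(K\beta)+C_KA},\qquad\text{so}\qquad\|M\|_2\le\|M'\|_4\,e^{1/(K\beta)+C_KA}.
\]

Since $\log M'$ is convex and Lipschitz in $\omega$, the function $\Psi(q)=q^{-1}\log\E(M')^q$ is convex by Theorem \ref{q:chen}. Take $q=\lfloor\sqrt{K/\beta}\rfloor$. By \eqref{e:replica}, integer moments increase with $\beta$. So Theorem \ref{q:high} with $n=T$ gives $\Psi(q)\le q^{-1}\log(Cm)+CqA$. Also $\Psi(-1)\ge-CA$ by \eqref{e:pm}. Hence, for small $\beta$,
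\[
\log\|M'\|_4=\Psi(4)\le\Psi(-1)+\frac{5(\Psi(q)-\Psi(-1))}{q+1}\le\Psi(-1)+\frac{20}{K\beta}+CA .
\]

Finally, let $x_*$ be a maximizer in the definition of $M'$. Then $M\ge M'w(x_*)$. Conditioning on $\mathcal F_{m'}$ and using \eqref{e:jensen} and \eqref{e:pm}, we get $\E M^{-1}\le e^{CA}\,\E(M')^{-1}$. Together with \eqref{e:M}, this shows that $\Psi(-1)\le(\mm(1)+o(1))/\beta$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

By \eqref{e:hup} with $f$ a point mass, $\|\max_{z\in\mathcal C_j}\mu_m(z,0)\|_2\le e^{CA}m^{-1}e^{-c|j|^2}$. Since $\nu_n$ has total mass one and $Z_{0,m}(z,0)=Z_m(z)\mu_m(z,0)$,
\[
\E\max\widetilde Z_{0,m}\nu_n\le\E\max_zZ_{0,m}(z,0)\le\sum_j\|M\|_2\,e^{CA}m^{-1}e^{-c|j|^2}.
\]
Similarly, \eqref{e:p2p} and the inequalities of Minkowski and Young give
\[
\E\sum_z(\widetilde Z_{0,m}\nu_n)(z)^2\le e^{CA}/m .
\]
By the Cauchy--Schwarz inequality, $V_{n+m}\ge(4\sum_z\rho_{n+m}(z)^2)^{-1}$. We conclude from \eqref{e:rev}, Lemma \ref{l:M} and Markov's inequality that, w.h.p.,
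\begin{equation}\label{e:Jup}
J_{n+m}\le m^{-1}e^{(\mm(1)+\varepsilon/2)/\beta},\qquad V_{n+m}\ge me^{-3A^2}.
\end{equation}

\subsection{Lower bound}
Set $K:=\lceil A^6\rceil$ and $t:=Km$. By Theorem \ref{q:free}, \eqref{e:pm} and superadditivity,
\begin{equation}\label{e:Ft}
-CA^7\le F_t\le t\,{\rm F}(\beta)\le-cA^6 .
\end{equation}

\begin{lem}\label{l:rate}
$F_t/(t\,{\rm F}(\beta))\to1$ as $\beta\to0$.
\end{lem}
\begin{proof}
Fix $\theta\in(0,1)$ and let constants depend on it. Define
\[
\kappa:=\sup_\rho\sum_j\E\big(\rho Z_{0,t}\one_{\mathcal C_j}\big)^\theta,
\]
where $\rho$ ranges over probability measures on $\mathcal C_0$. Decompose $Z_{it}(0)$ according to the cells visited at times $t,2t,\dots,it$. Subadditivity of $u\mapsto u^\theta$ and successive conditioning give $\E Z_{it}(0)^\theta\le\kappa^i$. Hence $\theta t\,{\rm F}(\beta)\le\log\kappa$.

By Jensen's inequality, the terms with $|j|>K^2$ add up to at most
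\[
\sum_{|j|>K^2}Ce^{-c|j|^2/K}\le Ce^{-cK^3}.
\]
Each of the other $O(K^4)$ terms is at most $\E(\rho Z_{0,t}\one)^\theta$. Let $f=Z_{m,t}\one$ and $k=\lceil A^4\rceil$. Average over the first $m$ steps of the environment, and split according to whether the walk is in $\Lambda_{k\sqrt m}$ at time $m$. We get
\[
\E(\rho Z_{0,t}\one)^\theta\le\E(\rho P^mf)^\theta\le C\,\E\bar f_k^{\,\theta}+Ce^{-ck^2}.
\]
Lemma \ref{l:apriori} gives $\E\log\bar f_k\le F_t+CA^5$, and $\E\bar f_k\le Ck^2$. By Lemma \ref{l:chen},
\[
\E\bar f_k^{\,\theta}\le\exp\big(\theta(1-\theta)F_t+CA^5\big).
\]
In view of \eqref{e:Ft}, the right side is larger than $e^{-ck^2}$ and $e^{-cK^3}$. We conclude that $t\,{\rm F}(\beta)\le(1-\theta)F_t+CA^5$. With \eqref{e:Ft} this gives $1\le F_t/(t\,{\rm F}(\beta))\le(1-\theta)^{-1}+o(1)$, and $\theta$ is arbitrary.
\end{proof}

Let $\delta:=e^{-A^8}$. Let $\mathcal D_n$ be the event that the cells with $\rho_n(\mathcal C_j)\le\delta$ carry at least half of the mass of $\rho_n$.

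\begin{lem}\label{l:dust}
$\lim_{\beta\to0}\limsup_{N\to\infty}N^{-1}\sum_{n=1}^N\P(\mathcal D_n)=0$.
\end{lem}
\begin{proof}
On $\mathcal D_n$ we have $\rho_n\ge\rho/2$, where $\rho$ is a probability measure that gives mass at most $2\delta$ to each cell. For such a measure, $\max\rho P^i\le C\delta/\min(i,m)$. Also $\E Z_t(0)^2\le(\E Z_m(0)^2)^K\le e^{CA^7}$. So \eqref{e:cov} gives, for small $\beta$,
\[
{\rm Var}(\rho Z_{0,t}\one)\le C\beta^2e^{CA^7}\delta\,(\log m+K)\le1 .
\]
By Lemma \ref{l:chen} with $p=1$, $\E\log\rho Z_{0,t}\one\ge-\log2$.

Thus the conditional expectation of $\log(Z_{n+t}(0)/Z_n(0))$ given $\mathcal F_n$ is at least $-2$ on $\mathcal D_n$. By \eqref{e:jensen} it is always at least $F_t$. Therefore
\[
F_{n+t}-F_n\ge F_t+(|F_t|-2)\,\P(\mathcal D_n).
\]
The average of the left side over $n\le N$ tends to $t\,{\rm F}(\beta)$. So the limsup in the statement is at most $(t\,{\rm F}(\beta)-F_t)/(|F_t|-2)$. This tends to zero by Lemma \ref{l:rate} and \eqref{e:Ft}.
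\end{proof}

\subsection{Proof of Theorem \ref{t:fav}}
Outside $\mathcal D_n$, more than half of the mass of $\rho_n$ lies in cells of mass greater than $\delta$. There are at most $1/\delta$ such cells, so $V_n\le me^{A^8}$.

Outside $\mathcal D_n$ there is also an $\mathcal F_n$-measurable translate of $\Lambda_{\sqrt m}$ with $\nu_n$-mass at least $\delta/4$. Apply \eqref{e:hlow} on this box, conditionally on $\mathcal F_n$, with $f=\nu_n$. W.h.p.,
\[
\widetilde Z_{0,m}\nu_n\ge\delta e^{-A^2}m^{-1}\widetilde Z_m
\]
everywhere on the box. By \eqref{e:M} and \eqref{e:rev}, it follows that w.h.p.\ either $\mathcal D_n$ occurs or
\[
J_{n+m}\ge m^{-1}e^{(\mm(1)-\varepsilon/2)/\beta}.
\]
Combine these two bounds with \eqref{e:Jup} and Lemma \ref{l:dust}. The shift of time by $m$ does not affect Ces\`aro limits. \qed

\appendix
\section{Moments of point-to-point partition functions and of their minors}\label{a:mom}
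We prove Proposition \ref{p:mom}. Fix an integer $q\ge2$. For $\bx\in(\Z^2)^q$ write $\|\bx\|=\sum_i|x_i|$. Let $\mathsf P=P^{\otimes q}$. For a pair $\alpha=\{i,j\}$, let $\Pi_\alpha$ be multiplication by $\one_{\{x_i=x_j\}}$, and let $\mathsf U=\exp(\beta^2\sum_\alpha\Pi_\alpha)$. Then
\begin{equation}\label{e:replica}
\E\prod_{i=1}^qZ_{0,t}(x_i,z_i)=(\mathsf{PU})^t(\bx,\bz).
\end{equation}
We use the standard bounds, valid for $s\ge1$ and $e\in\{\pm1\}^2$,
\begin{equation}\label{e:heat}
p_s(x)\le Cs^{-1}e^{-c|x|^2/s},\qquad|p_s(x+e)-p_s(x)|\le Cs^{-3/2}e^{-c|x|^2/s}.
\end{equation}

\subsection{One scale}
Let $\mathsf D_t:=(\mathsf{PU})^t-\mathsf P^t$, which has a non-negative kernel. The next estimate is in the spirit of \cite{DFT,GQT,CSZ23}, where the key bound for two different pairs originates.

\begin{lem}\label{l:block}
For $1\le t\le T$, the kernel $\mathsf D_t(\bx,\bz)e^{\|\bx-\bz\|/\sqrt t}$ has operator norm at most $C/\log(eT/t)$ on $\ell^2$.
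\end{lem}
\begin{proof}
For $0\le s\le t$, let $\hat p_s(x)=p_s(x)e^{|x|/\sqrt t}$, and let $\hat{\mathsf P}_s$ be convolution by $\hat p_s^{\otimes q}$. For $s\ge1$, $\hat p_s$ satisfies the first bound in \eqref{e:heat}. Using $e^u-1\le ue^u$, we also have
\begin{equation}\label{e:hat}
\|\hat p_s\|_{\ell^1}\le1+C\sqrt{s/t},\qquad\|\hat p_s\|_{\ell^2}^2\le p_{2s}(0)+C/\sqrt{st},
\end{equation}
and $\mathsf U-1\le\gamma\sum_\alpha\Pi_\alpha$ with $\gamma=\beta^2e^{q^2\beta^2}$.

Let $\mathcal H=\bigoplus_{s=1}^t\bigoplus_\alpha\Pi_\alpha\ell^2$. Define $\mathsf X,\mathsf Y:\ell^2\to\mathcal H$ and $\mathsf G:\mathcal H\to\mathcal H$ by
\[
(\mathsf Xu)_{s,\alpha}=\Pi_\alpha\hat{\mathsf P}_su,\qquad(\mathsf Yu)_{s,\alpha}=\Pi_\alpha\hat{\mathsf P}_{t-s}u,\qquad\mathsf G_{(s,\alpha),(s',\alpha')}=\one_{\{s<s'\}}\Pi_\alpha\hat{\mathsf P}_{s'-s}\Pi_{\alpha'} .
\]
Expand $(\mathsf{PU})^t$ in powers of $\mathsf U-1$ and use the triangle inequality in the weight. The kernel in the statement is then bounded entrywise by
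\begin{equation}\label{e:series}
\sum_{k\ge1}\gamma^k\,\mathsf X^*\mathsf G^{k-1}\mathsf Y .
\end{equation}

The symmetric matrix $\Pi_\alpha\hat{\mathsf P}_s\hat{\mathsf P}_{s'}\Pi_\alpha$ has row sums at most
\[
C\|\hat p_s*\hat p_{s'}\|_{\ell^2}^2\le C/(1+s+s').
\]
Hilbert's inequality, applied for each $\alpha$, gives $\|\mathsf X\|+\|\mathsf Y\|\le C$.

By \eqref{e:hat}, a block $\mathsf G_{\alpha\alpha}$ has row and column sums at most
\[
\sum_{s=1}^t\|\hat p_s\|_{\ell^2}^2\|\hat p_s\|_{\ell^1}^{q-2}\le R_t+C .
\]
Now let $\alpha=\{i,j\}\ne\alpha'=\{k,l\}$, with $i\notin\alpha'$, and put $h_\alpha(\bx)=(1+|x_i-x_j|)^{-1}$. Summing first over $z_i$ produces a factor at most $Cs^{-1/2}$, so
\[
\sum_{s=1}^t\sum_{\bz:\,z_k=z_l}\hat{\mathsf P}_s(\bx,\bz)h_\alpha(\bz)\le C\sum_{s\ge1}s^{-3/2}e^{-c|x_k-x_l|^2/s}\le Ch_{\alpha'}(\bx).
\]
The same holds with $\alpha$ and $\alpha'$ exchanged. Schur's test gives $\|\mathsf G_{\alpha\alpha'}\|\le C$. Altogether $\|\mathsf G\|\le R_t+C$.

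Since $\beta^2R_T\le1$, there is $\eta=\eta(q)>0$ such that, for $t\le\eta T$,
\[
1-\gamma\|\mathsf G\|\ge\beta^2(R_T-R_t-C)\ge c\beta^2\log(eT/t).
\]
Summing \eqref{e:series} proves the lemma for such $t$. For $\eta T<t\le T$, write $(\mathsf{PU})^t$ as a product of a bounded number of powers $(\mathsf{PU})^{t'}$ with $t'\le\eta T$. Each of them has bounded weighted norm.
\end{proof}

\subsection{Many scales}
For $\mathbf a\in(\Z^2)^q$ define
\[
\|u\|_{t,\mathbf a}:=t^{q/2}\big\|e^{\|\cdot-\mathbf a\|/\sqrt t}u\big\|_{\ell^2}.
\]
Let $\mathcal S_0$ be the set of all functions. For $1\le k\le q/2$, let $\mathcal S_k$ consist of the functions with two properties. They are supported on configurations whose $q$ points have the same parity, and they change sign when $x_{2i-1}$ and $x_{2i}$ are exchanged, for each $i\le k$. Both $\mathsf P$ and $\mathsf U$ preserve $\mathcal S_k$.

\begin{lem}\label{l:scales}
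Let $\mathsf Q$ be $\mathsf{PU}$ or its transpose. Let $u\in\mathcal S_k$, and assume that $\mathbf a=\mathbf 0$ if $k\ge1$. For $1\le s\le t\le T$,
\[
\|\mathsf Q^{t-s}u\|_{t,\mathbf a}\le H_t^C(s/t)^{k/2}\|u\|_{s,\mathbf a}.
\]
\end{lem}
\begin{proof}
We drop $\mathbf a$ from the notation and first show that
\begin{equation}\label{e:free}
\|\mathsf P^{t-s}u\|_t\le C(s/t)^{k/2}\|u\|_s .
\end{equation}
By translation invariance of $\mathsf P$ we may take $\mathbf a=\mathbf0$ here. If $t\le16s$, then \eqref{e:free} follows from Young's inequality and \eqref{e:hat}.

Let $t>16s$ and put $g_x=p_{t-s}(\cdot-x)$. In the formula $\mathsf P^{t-s}u=\sum_\bx u(\bx)\bigotimes_ig_{x_i}$, antisymmetry lets us replace $g_x\otimes g_{x'}$, in each of the first $k$ pairs, by
\[
\tfrac12\big(g_x\otimes(g_{x'}-g_x)-(g_{x'}-g_x)\otimes g_x\big).
\]
Join $x$ to $x'$ by $|x-x'|$ diagonal steps that stay close to the segment. By \eqref{e:heat}, the one-particle norms $\|\cdot\|_t$ of $g_x$ and of $g_{x'}-g_x$ are at most $Ce^{|x|/\sqrt t}$ and $C|x-x'|t^{-1/2}e^{(|x|+|x'|)/\sqrt t}$. Since $2/\sqrt t\le1/(2\sqrt s)$,
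\[
\|\mathsf P^{t-s}u\|_t\le C\sum_\bx|u(\bx)|\Big(\frac{\|\bx\|}{\sqrt t}\Big)^ke^{\|\bx\|/(2\sqrt s)} .
\]
The Cauchy--Schwarz inequality gives \eqref{e:free}.

Now let $s_j=\min(2^js,t)$ and $u_j=\mathsf Q^{s_j-s}u$, up to the first $j$ with $s_j=t$. Put
\[
v_j:=(\mathsf Q^{s_{j+1}-s_j}-\mathsf P^{s_{j+1}-s_j})u_j\in\mathcal S_k .
\]
Then $u_i=\mathsf P^{s_i-s}u+\sum_{j<i}\mathsf P^{s_i-s_{j+1}}v_j$. Lemma \ref{l:block} gives
\[
\|v_j\|_{s_{j+1}}\le C\|u_j\|_{s_j}/\log(eT/s_j).
\]
By \eqref{e:free}, the numbers $y_j=s_j^{k/2}\|u_j\|_{s_j}$ satisfy
\[
y_i\le Cy_0+C\sum_{j<i}\frac{y_j}{\log(eT/s_j)} .
\]
Since $\sum_j1/\log(eT/s_j)\le C\log H_t$, Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:mom}}
Let $\mathsf Q=\mathsf{PU}$, $t_1=\lfloor t/2\rfloor$ and $t_2=t-t_1$. Fix an even integer $k\ge2p$. Lemma \ref{l:scales} for $\mathcal S_0$, with $s=1$ and centered at the point mass, shows that $(\mathsf Q^*)^{t_1}\delta_\bx$ and $\mathsf Q^{t_2}\delta_\bz$ have $\ell^2$ norms at most $H_t^Ct^{-q/2}$. With $q=k$, \eqref{e:replica} and the Cauchy--Schwarz inequality give
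\begin{equation}\label{e:flat1}
\|Z_{0,t}(0,z)\|_k\le H_t^Ct^{-1}.
\end{equation}

For the determinant, take $q=2k$. By translation we may assume that $x=0$ and $1\le|y|\le2\sqrt t$. Put
\[
u=(\delta_0\otimes\delta_y-\delta_y\otimes\delta_0)^{\otimes k}\in\mathcal S_k,\qquad\bz=(z,z',\dots,z,z').
\]
Then $\E\Delta_t^k=\langle(\mathsf Q^*)^{t_1}u,\mathsf Q^{t_2}\delta_\bz\rangle$.

Let $s=\min(|y|^2,t_1+1)$. The function $u$ is a signed sum of $2^k$ point masses $\delta_\bx$ with $\|\bx\|\le C\sqrt s$. Apply Lemma \ref{l:scales} for $\mathcal S_0$ to each of them, and move the center from $\bx$ to $\mathbf0$. This gives $\|(\mathsf Q^*)^{s-1}u\|_{s,\mathbf0}\le H_t^C$. Then apply the lemma for $\mathcal S_k$ between the times $s$ and $t_1+1$. We obtain
\[
\|(\mathsf Q^*)^{t_1}u\|_{\ell^2}\le H_t^C(|y|^2/t)^{k/2}t^{-q/2},
\]
and hence
\begin{equation}\label{e:flat2}
\|\Delta_t(x,y;z,z')\|_k\le H_t^C\,\frac{|x-y|}{\sqrt t}\,t^{-2}.
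\end{equation}

It remains to add the Gaussian factors. We have $\|Z_{0,t}(0,z)\|_1=p_t(z)$. For $x,y\in\Lambda_{\sqrt t}$, two walks started at $x$ and $y$ may collide, so we bound the first moment of $\Delta_t$ by the Cauchy--Schwarz inequality and \eqref{e:p2p}, once the latter is known.

To get \eqref{e:p2p}, interpolate $L^p$ between $L^1$ and $L^k$, using \eqref{e:heat} and \eqref{e:flat1}. The weight of $L^1$ in this interpolation lies in $(0,1/2]$. It follows that
\[
\|\Delta_t(x,y;z,z')\|_1\le H_t^Ct^{-2}e^{-c(|z|^2+|z'|^2)/t},\qquad x,y\in\Lambda_{\sqrt t}.
\]
The same interpolation between this bound and \eqref{e:flat2} gives \eqref{e:det}. \qed

\section{Results quoted from the literature}\label{a:quoted}
\begin{thm}[\cite{CNZ1} for $\hat\beta<1$, \cite{CNZ2} for $\hat\beta=1$]\label{q:max}
Let $0<\hat\beta\le1$ and $\beta=\hat\beta/\sqrt{R_n}$. In probability, as $n\to\infty$,
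\[
(\log n)^{-1/2}\max_{x\in\Z^2,\,|x|\le\sqrt n}\log Z_n(x)\to2\sqrt2\,\big(1-\sqrt{1-\hat\beta^2}\big)/\hat\beta .
\]
\end{thm}

\begin{thm}[\cite{CSZ20}]\label{q:ew}
Let $0<\hat\beta<1$, $\beta=\hat\beta/\sqrt{R_n}$, $\tau\in\mathbb N$ and $\psi\in C_c^\infty(\mathbb R^2)$. Then $(\beta n)^{-1}\sum_{x\in\Z^2}\psi(x/\sqrt n)(\log Z_{\tau n}(x)-F_{\tau n})$ converges in law to a centered Gaussian variable of variance
\[
\frac1{1-\hat\beta^2}\iint\psi(x)\psi(y)\int_0^\tau\frac{e^{-\|x-y\|_2^2/(2s)}}{2\pi s}\,ds\,dx\,dy .
\]
\end{thm}

The remaining statements on polymers are used only for Theorem \ref{t:fav}.

\begin{thm}[{\cite[Lemma 2.2]{CNZ2}}, based on \cite{CN}]\label{q:high}
Let $\beta^2=1/R_n$ with $n$ large. If $\sqrt n\le t\le n/\log n$, and $q\ge2$ is an integer with $q^2\le\log(n/t)$, then $\E Z_t(0)^q\le\exp(Cq^2\log\log n)$, where $C$ does not depend on $n,t,q$.
\end{thm}

\begin{thm}[\cite{BCT}; see \cite{BN} for the two-sided bound]\label{q:free}
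There is $c>0$ such that ${\rm F}(\beta)\le-c\,e^{-\pi/\beta^2}$ for all small $\beta$.
\end{thm}

Finally, we use the following general fact throughout.

\begin{thm}[{\cite[Theorem 1]{Chen}}]\label{q:chen}
Let $G$ be a convex Lipschitz function of a standard Gaussian vector. Then $q\mapsto q^{-1}\log\E e^{qG}$, extended by $\E G$ at $q=0$, is convex on $\mathbb R$.
\end{thm}

\end{document}
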